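\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\un}[1]{\langle #1\rangle}

\title{Undecidability of the local-global problem for homogeneous spaces over $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of any $p$-adic curve. We prove that no algorithm decides whether a homogeneous space of $\SL_n$ over $K$ has a rational point, even if its geometric stabilizers are finite $p$-groups of class at most $2$ and it has points over every henselization of $K$. Hence no obstruction that can be certified by a finite computation accounts for all failures of the local-global principle on such spaces. In Galois-theoretic terms, the solvability of finite embedding problems over $K$ is undecidable. The proof uses the Lichtenbaum duality and Kato's filtration of the Brauer group to encode equations over a global function field as relations between symbols. We also show that weak approximation problems for varieties of the form $\SL_n/H$ are undecidable.
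\end{abstract}

\section{Introduction}

Over a number field, a conjecture of Colliot-Th\'el\`ene predicts that the Brauer--Manin obstruction governs the rational points of all homogeneous spaces of connected linear groups. Borovoi \cite{Bor} proved this for connected stabilizers and, in the case of $\SL_n$, for abelian ones. Harpaz and Wittenberg \cite{HW} treated finite stabilizers that are supersolvable for the outer Galois action.

There is a parallel theory over the function field $K$ of a curve over a $p$-adic field, in which reciprocity laws in degree $3$ replace the Brauer--Manin pairing (cf.\ \cite{CTPS}). The resulting obstruction controls torsors under tori, by work of Harari, Scheiderer and Szamuely \cite{HS,HSS}. Linh \cite{Linh} extended this to homogeneous spaces of $\SL_n$ whose stabilizers are extensions of groups of multiplicative type by unipotent groups. This covers finite abelian stabilizers. Zhang \cite{Zhang} obtained results of the same kind for strong approximation. Further obstructions are studied by Tian \cite{Tian} and, over geometric global fields, by Gambardella and Linh \cite{GL}.

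These results leave open whether some effective refinement of the reciprocity obstruction controls \emph{all} homogeneous spaces over $K$. We show that none does, and that the difficulty appears as soon as abelian stabilizers are replaced by nilpotent ones of class $2$. Throughout, $p$ is any prime, $X$ is a smooth proper geometrically integral curve over a finite extension $k$ of $\QQ_p$, and $K=k(X)$.

\begin{thm}\label{main}
There are a finite Galois extension $L/K$, with group $\Gamma$, and a computable sequence of surjections of finite groups $G_i\to\Gamma$, whose kernels $H_i$ are $p$-groups of class at most $2$, with the following properties.
\begin{enumerate}
\item[(1)] Each embedding problem $G_i\to\Gamma$ has a solution over the henselization of $K$ at every non-trivial valuation.
\item[(2)] The set of $i$ for which it has a solution over $K$ is recursively enumerable but not recursive.
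\end{enumerate}
\end{thm}

The extension $L/K$ is fixed, so an instance of this problem is a finite object although $K$ is uncountable. Embed $G_i$ into some $\SL_n$ and put $Z_i=(\SL_n\times_K\Spec L)/G_i$. This is a homogeneous space of $\SL_n$ with geometric stabilizer $H_i$.

\begin{thm}\label{homog}
Each $Z_i$ has points over the henselization of $K$ at every non-trivial valuation, but no algorithm decides whether $Z_i(K)\neq\emptyset$. Moreover, every recursively enumerable subset of $\{i\mid Z_i(K)=\emptyset\}$ has infinite complement in that set.
\end{thm}

Thus an obstruction whose presence can always be certified by a finite computation misses infinitely many of these counterexamples to the local-global principle. This holds whether one uses the closed points of $X$ as places or all valuations of $K$. The same phenomenon occurs for approximation on spaces that have a rational point.

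\begin{thm}[Theorem \ref{WA}]
There is a finite set $S$ of closed points of $X$ such that no algorithm decides, for $Z=\SL_n/H$ with $H$ a finite $K$-group of $p$-power order and class at most $2$, whether a given orbit of $\prod_{x\in S}\SL_n(K_x)$ in $\prod_{x\in S}Z(K_x)$ lies in the closure of $Z(K)$.
\end{thm}

Undecidability results for \emph{arbitrary} varieties over $p$-adic function fields go back to Kim and Roush \cite{KR}; see also \cite{MB05}. They use elliptic curves and do not apply to homogeneous spaces of linear groups. Our unknowns are only classes in $K^\times/K^{\times p}$, and our equations are only relations between symbols in $\Br K$.

In Section 2 we fix a valuation $v$ of $K$ whose residue field $F$ is a global function field. We construct symbol equations that force a class to be close to $1$ at $v$. The Lichtenbaum duality shows that these equations nevertheless have many solutions over $K$. The idea of detecting valuations by cyclic algebras and a local-global principle is familiar from definability theory (cf.\ \cite{Rum,Poo}), where the addition of the field is available. In Section 3 we recover the addition and multiplication of $F$ from symbols, and apply the negative solution of Hilbert's tenth problem over $F$. Section 4 treats weak approximation.

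\section*{Preliminaries}

\subsection*{$p$-adic function fields}
We write $X^{(1)}$ for the set of closed points of $X$, and $K_x$ and $k(x)$ for the completion and the residue field at $x\in X^{(1)}$. The $p$-torsion subgroup ${}_p\Br X$ is finite, being a quotient of $H^2(X,\mu_p)$. By the Lichtenbaum duality \cite[Theorem 4]{Lic}, an element of $\Br X$ vanishing at all closed points is zero. We use this in the following form, recalled for instance in \cite[\S3.2]{Zhang}.

\begin{thm}[Lichtenbaum]\label{lich}
The map $\Br K\to\prod_{x\in X^{(1)}}\Br K_x$ is injective.
\end{thm}

\subsection*{Symbols and Kato's filtration}
Let $M$ be a field of characteristic $0$ containing a fixed primitive $p$th root of unity $\zeta$, and in which $-1$ is a $p$th power. The symbol $(a,b)\in{}_p\Br M$ is the cup product of the Kummer classes of $a$ and $b$. It is bimultiplicative and satisfies $(a,a)=(1+a,a)=0$. Every class split by $M(\sqrt[p]a)$ has the form $(a,y)$ (cf.\ \cite[\S4.7]{GS}). Expanding $(1+\alpha(1+\beta),\alpha(1+\beta))=0$ gives
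\begin{equation}\label{identity}
(1+\alpha,1+\beta)=-\Big(1+\frac{\alpha\beta}{1+\alpha},\ \alpha(1+\beta)\Big)
\end{equation}
whenever all the entries are non-zero.

Now let $E$ be such a field, complete for a normalized discrete valuation $v$, with uniformizer $\pi$ and residue field $F$ of characteristic $p$. Put $N=p\,v(\zeta-1)$. For $s\geq1$, a class in $E^\times/E^{\times p}$ has \emph{level $\geq s$} if it meets $1+\pi^s\OO_E$. A class not of level $\geq1$ has level $0$.

A class of level $0$ is represented by $\pi^rb$, with $b$ a unit and either $p\nmid r$ or $\bar b\notin F^p$. A class of exact level $\ell$, with $0<\ell<N$, is represented by $1+\pi^\ell a$ with $\bar a\neq0$. If $p\mid\ell$, then $\bar a\notin F^p$, because
\[
(1+\pi^jb)^p\equiv1+\pi^{pj}b^p\pmod{\pi^{pj+1}}\qquad(0<pj<N).
\]
It follows that the Kummer extension defined by a class of level $<N$ either is totally ramified of degree $p$ or has a purely inseparable residue extension of degree $p$.

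Let $U^m\subseteq{}_p\Br E$ be the subgroup generated by the symbols $(c,y)$ with $c$ of level $\geq m$.

\begin{thm}[Kato, cf.\ {\cite[Theorem 2]{Kato}} and {\cite[\S\S4--5]{BK}}]\label{kato}
For $0<m<N$ there is a homomorphism $\rho_m$ on $U^m$, vanishing on $U^{m+1}$, such that for $a\in\OO_E$, $b\in\OO_E^\times$ and $r\in\mathbb Z$,
\[
\rho_m(1+\pi^ma,\pi^rb)=
\begin{cases}
\bar a\dlog\bar b-\dfrac rm\,d\bar a\ \in\Omega^1_F&\text{if }p\nmid m,\\[2mm]
r\bar a\ \in F/F^p&\text{if }p\mid m.
\end{cases}
\]
\end{thm}

The first formula is usually stated for $r=0$. The general case follows from $(1+\pi^ma,\pi^ma)=0$.

\subsection*{Embedding problems and homogeneous spaces}
Let $L/K$ be finite Galois with group $\Gamma$, and let $G\to\Gamma$ be a surjection of finite groups with kernel $H$. A \emph{solution} over a field $M\supseteq K$ is a continuous lift $\Gal(\overline M/M)\to G$ of the natural map to $\Gamma$. It need not be surjective.

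Embed $G$ into $\SL_n$ and put $Z=(\SL_n\times_K\Spec L)/G$. Since $H^1(M,\SL_n)=1$, taking fibres of the $G$-torsor $\SL_n\times_K\Spec L\to Z$ gives a bijection
\begin{equation}\label{orbits}
\SL_n(M)\backslash Z(M)\ \simeq\ \{\text{solutions over }M\}/H\text{-conjugacy}
\end{equation}
(cf.\ \cite{PS}).

Let $K'/K$ be a finite extension containing $\zeta$ and a $p$th root of $-1$. Fix finitely many \emph{parameters} in $K'^\times$. A \emph{symbol system} is a finite set of equations $\sum_j(A_j,B_j)=0$, where the $A_j$ and $B_j$ are Laurent monomials in the parameters and in some unknowns. Over a field $M\supseteq K'$, the unknowns range over $M^\times/M^{\times p}$.

\begin{lem}\label{translate}
There are a finite Galois extension $L/K$, with group $\Gamma$, and an algorithm attaching to each symbol system a surjection $G\to\Gamma$ with the following properties. Its kernel has class at most $2$ and exponent dividing $p^2$. For every field $M\supseteq K$, its solutions over $M$ map, functorially in $M$, onto the families of solutions of the system over the factors of $M\otimes_KK'$.
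\end{lem}

\begin{proof}
Choose $L$ containing $K'$ and $p$th roots of the parameters, and put $\Gamma'=\Gal(L/K')$. Suppose the system has $n$ unknowns and $r$ equations. Each monomial defines a character $\Gamma'\times\FF_p^n\to\FF_p$, the unknowns giving the coordinates of $\FF_p^n$. Each equation therefore defines a $2$-cocycle $(g,h)\mapsto\sum_jA_j(g)B_j(h)$. Let $G'$ be the resulting central extension of $\Gamma'\times\FF_p^n$ by $\FF_p^r$.

Over a field containing $K'$, a lift to $\Gamma'\times\FF_p^n$ is a choice of $n$ Kummer classes. It lifts further to $G'$ if and only if the $r$ equations hold. The kernel $H'$ of $G'\to\Gamma'$ is a central extension of $\FF_p^n$ by $\FF_p^r$.

Let $d=[K':K]$. Coset representatives give an embedding $\Gamma\hookrightarrow\Gamma'\wr S_d$. Define $G$ to be the inverse image of $\Gamma$ in $G'\wr S_d$, so that the kernel of $G\to\Gamma$ is $(H')^d$. A torsor under $G'\wr S_d$ is an \'etale algebra of degree $d$ together with a $G'$-torsor over it. Hence solving $G\to\Gamma$ over $M$ amounts to solving $G'\to\Gamma'$ over $M\otimes_KK'$.
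\end{proof}

\subsection*{Hilbert's tenth problem}
\begin{thm}[Pheidas, Videla, Shlapentokh, Eisentr\"ager \cite{Phe,Vid,Shl,Eis}]\label{H10}
Let $F$ be the function field of a curve over a finite field. No algorithm decides whether a polynomial in several variables, with coefficients in $F$, has a zero with coordinates in $F$.
\end{thm}

The coefficients are given as rational expressions in a fixed finite set of generators of $F$.

\section{Detecting principal units by symbols}

\subsection{A ring of functions}
By Lemma \ref{translate}, we may construct our symbol systems after replacing $k$ by a finite extension. We therefore assume that $k$ contains $\zeta$ and a $p$th root of $-1$, and that its absolute ramification index is at least $p+2$. Let $\pi$ be a uniformizer of $k$ and $\FF_q$ its residue field.

By semistable reduction, we may also assume that $X$ has a normal projective model $\mathcal X/\OO_k$ with reduced special fibre. We may further assume that this fibre has a geometrically integral component $C$ with an $\FF_q$-point $P$ at which $\mathcal X$ is smooth.

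Let $v$ be the valuation of $K$ defined by $C$, let $E$ be the completion, and let $F=\FF_q(C)$. Then $\pi$ is a uniformizer of $E$, and $N\geq p+3$. Levels will always refer to $E$. Fix $\varepsilon\in k^\times$ such that $k(\sqrt[p]\varepsilon)/k$ is unramified of degree $p$.

\begin{lem}\label{coordinate}
There is $t\in K$ such that $v$ is the only extension to $K$ of the Gauss valuation of $k(t)$, and $\bar t\in F$ has a pole of order prime to $p$ at $P$. In particular $F/\FF_q(\bar t)$ is separable.
\end{lem}

\begin{proof}
Lift $P$ to a section $\sigma$ of $\mathcal X$. The maps $H^1(\mathcal X,\OO((n-1)\sigma))\to H^1(\mathcal X,\OO(n\sigma))$ are surjective, and these modules have finite length for large $n$. The maps are thus eventually bijective. So for some large $n$ prime to $p$, there is a global section $t$ of $\OO(n\sigma)$ generating it along $\sigma$.

This section defines a morphism $\mathcal X\to\mathbb P^1_{\OO_k}$ with polar divisor $n\sigma$. The components of the special fibre other than $C$ miss $\sigma$, so they are contracted. Hence $C$ is the only component dominating $\mathbb P^1_{\FF_q}$, which proves the lemma.
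\end{proof}

\begin{construction}\label{ring}
Call a monic polynomial $h\in\OO_k[t]$ \emph{admissible} if all irreducible factors of its reduction have degree divisible by $p$. Put
\[
\RR_0=\{g/h\mid g\in\OO_k[t],\ h\text{ admissible},\ \deg g\leq\deg h\},
\]
and let $\RR$ be the integral closure of $\RR_0$ in $K$.

If $f$ is admissible of degree $p$, then $\RR_0$ is a localization of the ring of functions on $\mathbb P^1_{\OO_k}\setminus\{f=0\}$. So $\RR_0$ is normal and noetherian, and $\RR$ is finite over it. The elements of $1+\pi\RR_0$ are units, so $\pi$ lies in the Jacobson radical of $\RR_0$, and hence in that of $\RR$. In particular $1+\pi^s\RR$ is a group for every $s\geq1$.

By Lemma \ref{coordinate}, the centre of $v$ is the only height one prime of $\RR$ containing $\pi$. Therefore $R:=\RR/\pi\RR$ is a domain with fraction field $F$. It is finite over a localization of the coordinate ring of an affine curve over $\FF_q$, so $R/aR$ is finite for every $a\neq0$.
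\end{construction}

\begin{lem}\label{alternative}
Let $M\supseteq K$ be either a field that is henselian for a valuation extending that of $k$, or the henselization of $K$ at a non-trivial valuation. Then $\varepsilon\in M^{\times p}$ or $1+\pi^{N+1}\RR\subseteq M^{\times p}$.
\end{lem}

\begin{proof}
Consider the first case, and suppose $\varepsilon\notin M^{\times p}$. Then the residue field of $M$ does not contain $\FF_{q^p}$. If $t\in\OO_M$, every admissible $h(t)$ is consequently a unit. If $t\notin\OO_M$, the condition $\deg g\leq\deg h$ gives $g/h\in\OO_M$. In both cases $\RR_0\subseteq\OO_M$, and so $\RR\subseteq\OO_M$. For $r\in\OO_M$, divide the equation $(1+(\zeta-1)y)^p=1+\pi^{N+1}r$ by $(\zeta-1)^p$. It reduces to $y^p-y=0$, so it has a root by Hensel's lemma.

Now let $M$ be the henselization at a non-trivial valuation $\nu$. If $\nu$ extends the valuation of $k$, we are in the first case. If $\nu$ is trivial on $k$, it comes from some $x\in X^{(1)}$. Then $M$ is henselian for the composite of $\nu$ with the valuation of $k(x)$, and we are again in the first case. Otherwise the henselization of $k$ at $\nu$ carries two independent henselian valuations. It is algebraically closed by F.~K.~Schmidt's theorem, so $\varepsilon\in M^{\times p}$.
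\end{proof}

\subsection{Unramified classes}
Each condition defined below is a symbol system with auxiliary unknowns. We say that it \emph{holds} over a field if these unknowns can be solved for in that field. Every occurrence of a condition uses new auxiliary unknowns.

\begin{df}
The condition $T(n)$ consists of the equations
\[
(\varepsilon n,y)=(\varepsilon,\pi),\qquad(\varepsilon n,y')=(\varepsilon,t).
\]
\end{df}

\begin{prop}\label{T}
If $n\in1+\pi^{N+1}\RR$, then $T(n)$ holds over $K$. If $T(n)$ holds over $E$, then $n$ has level $\geq N$.
\end{prop}

\begin{proof}
Let $n\in1+\pi^{N+1}\RR$. The field $K'=K(\sqrt[p]{\varepsilon n})$ is the function field of a $p$-adic curve. Let $M$ be its completion at a closed point. It is henselian for a composite valuation extending that of $k$, so $\varepsilon$ or $n$ is a $p$th power in $M$ by Lemma \ref{alternative}. Since $\varepsilon n$ is a $p$th power, so is $\varepsilon$. Thus $(\varepsilon,\pi)$ and $(\varepsilon,t)$ vanish over every such $M$. By Theorem \ref{lich} they vanish over $K'$, which gives $T(n)$.

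Conversely, suppose $T(n)$ holds over $E$, so that $E'=E(\sqrt[p]{\varepsilon n})$ splits both classes. Assume that $\varepsilon n$ has level $<N$. The residue field of $E'$ is then purely inseparable over $F$. So $E'(\sqrt[p]\varepsilon)/E'$ is unramified of degree $p$, and both $\pi$ and $t$ are norms for this extension.

If $E'/E$ has residue degree $p$, then $\pi$ is a uniformizer of $E'$ and cannot be a norm. If $E'/E$ is totally ramified, then $\bar t$ is a norm from $F\FF_{q^p}$ to $F$. Its order at the rational point $P$ is then divisible by $p$, contrary to Lemma \ref{coordinate}. Hence $\varepsilon n$ has level $\geq N$. So does $\varepsilon$, which defines an unramified extension, and therefore so does $n$.
\end{proof}

\subsection{Classes of given level}
From now on $m=p+1$. Let $\Lambda\subseteq\Omega^1_F$ be the finite set of the forms $\rho_m(\beta_E)$, for $\beta\in{}_p\Br X$ with $\beta_E\in U^m$.

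Quotients of admissible polynomials of equal degree are units of $\RR$. Their reductions have infinitely many logarithmic differentials, and these remain distinct in $\Omega^1_F$ by separability. We can thus fix $w,w'\in\RR^\times$ such that $\dlog\bar w$ and $\dlog\bar w'$ are non-zero, and their ratio is not a ratio of two elements of $\Lambda$. Then $\bar w\notin F^p$, and for $a\in F$,
\begin{equation}\label{generic}
a\dlog\bar w\in\Lambda\ \text{ and }\ a\dlog\bar w'\in\Lambda\quad\Longrightarrow\quad a=0.
\end{equation}

\begin{df}
For $2\leq s\leq N$, the condition $D_s(c)$ consists of
\[
(c,1+\pi^jw^i)=(n_{ij},y_{ij}),\qquad T(n_{ij}),
\]
for $i\in\{1,2\}$ and $N+1-s\leq j\leq N-1$.
\end{df}

\begin{prop}\label{D}
If $c\in1+\pi^s\RR$, then $D_s(c)$ holds over $K$. If $D_s(c)$ holds over $E$, then $c$ has level $\geq s-1$.
\end{prop}

\begin{proof}
Write $c=1+\alpha$ and $\beta=\pi^jw^i$. If $\alpha=0$, take $n_{ij}=1$. Otherwise use \eqref{identity} with $n_{ij}=1+\alpha\beta/(1+\alpha)$. This element lies in $1+\pi^{N+1}\RR$, so Proposition \ref{T} applies.

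Conversely, $D_s(c)$ and Proposition \ref{T} imply that all the symbols $(c,1+\pi^jw^i)$ lie in $U^N$. Suppose that $c$ has exact level $\ell\leq s-2$, and take $j=N-1-\ell$. We apply $\rho_{N-1}$, noting that $N-1\equiv-1\pmod p$.

If $\ell=0$, write $c=\pi^rb$. We obtain
\[
\dlog\bar b+ri\dlog\bar w=0\qquad(i=1,2).
\]
Hence $p\mid r$ and $\bar b\in F^p$, a contradiction.

If $\ell>0$, write $c=1+\pi^\ell a$. By \eqref{identity} we obtain $\bar a\bar w^i\dlog\bar a+\ell\,d(\bar a\bar w^i)=0$, that is,
\[
(1+\ell)\,d\bar a+\ell i\,\bar a\dlog\bar w=0\qquad(i=1,2).
\]
Subtracting the two equations gives $p\mid\ell$, and then $d\bar a=0$. So $\bar a\in F^p$, again a contradiction.
\end{proof}

For $r\in\RR$, put $\un r=1+\pi^mr$. Then
\begin{equation}\label{additive}
\un r\un{r'}\equiv\un{r+r'}\pmod{\pi^{m+2}\RR}.
\end{equation}
For a class $c=1+\pi^ma$ of level $\geq m$, put $\lambda(c)=\bar a\in F$. This is well defined and additive in $c$, because $\rho_m(c,w)=\lambda(c)\dlog\bar w$. It vanishes on classes of level $\geq m+1$.

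\begin{df}
The condition $Q(c,B)$ consists of $(cn,B)=0$ and $D_{m+2}(n)$.
\end{df}

\begin{lem}\label{Q}
\leavevmode
\begin{enumerate}
\item[(1)] Let $b,r\in\RR$ with $b\neq0$. If $c\equiv\un{br^p}\pmod{\pi^{m+2}\RR}$, then $Q(c,\pi b)$ holds over $K$.
\item[(2)] Let $b\in\OO_E^\times$. If $c$ has level $\geq m$ and $Q(c,\pi^rb)$ holds over $E$, then
\[
\lambda(c)\dlog\bar b=r\,d\lambda(c).
\]
\item[(3)] Let $b\in\OO_E^\times$. If $D_m(c)$ and $Q(c,\pi b)$ hold over $E$, then $c$ has level $\geq m$ and $\lambda(c)\in\bar bF^p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $n=\un{br^p}/c\in1+\pi^{m+2}\RR$. If $r=0$ then $cn=1$. Otherwise $z=\pi^{p+1}br^p$ equals $\pi b$ up to a $p$th power, so $(cn,\pi b)=(1+z,z)=0$.

(2) By Proposition \ref{D}, the class $n$ has level $\geq m+1$. Apply $\rho_m$ to $(cn,\pi^rb)=0$ and use $m\equiv1\pmod p$.

(3) By Proposition \ref{D}, we may write $cn=1+\pi^pa$. Applying $\rho_p$ to $(cn,\pi b)=0$ gives $\bar a\in F^p$. So $cn$, and with it $c$, has level $\geq p+1=m$. Finally (2) with $r=1$ says that $d(\lambda(c)/\bar b)=0$.
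\end{proof}

\section{Undecidability of the local-global problem}

\subsection{Equations over the residue field}
We shall lift solutions of equations from $R$, but recover solutions only in $F$. So we need systems for which the two notions of solvability agree. The proof below is a variant of a standard way of expressing non-vanishing in a ring (cf.\ \cite{MB07}).

\begin{lem}\label{systems}
There are a finite set $\Theta\subseteq R$ containing $1$ and a computable sequence of finite systems $\Sigma_i$ of equations of the forms
\[
\xi+\eta=\omega,\qquad\xi\eta=\omega,\qquad\xi=\theta\quad(\theta\in\Theta),
\]
such that $\Sigma_i$ is solvable in $F$ if and only if it is solvable in $R$. The set of $i$ for which this happens is recursively enumerable but not recursive.
\end{lem}

\begin{proof}
Write $\wp(y)=y^p-y$, and let $f$ be admissible of degree $p$. The elements $\bar f^{-j}\in R$, for $j>0$ prime to $p$, are independent modulo $\wp(\FF_q(\bar t))$. Only finitely many Artin--Schreier classes die in the finite extension $F$. So there are $h_1,h_2\in R$ that are $\FF_p$-independent modulo $\wp(F)$. Put
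\[
g(y)=\prod_{(i,j)\in\FF_p^2\setminus\{0\}}\big(\wp(y)-ih_1-jh_2\big).
\]
This polynomial has no root in $F$. It has a root in $R/aR$ for every non-zero $a\in R$. Indeed, that ring is a product of finite local rings. In each residue field the cokernel of $\wp$ has order $p$, so one factor of $g$ has a simple root, which lifts by Hensel's lemma.

Let $\Theta$ contain $0,\pm1,h_1,h_2$ and generators of the field $F$. Given a polynomial over $F$, clear denominators so that its coefficients lie in $\FF_p[\Theta]$, and homogenize it to $\Phi(\xi_0,\dots,\xi_r)$. Consider the equations
\[
\Phi(\xi_0,\dots,\xi_r)=0,\qquad\xi_0z=g(y).
\]
A solution in $F$ has $\xi_0\neq0$, so it gives a zero of the original polynomial. Conversely, a zero of that polynomial, written with a common denominator $\xi_0\in R$, gives a solution in $R$. Introducing unknowns for intermediate sums and products puts the equations in the required form. Now enumerate all polynomials and apply Theorem \ref{H10}.
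\end{proof}

\subsection{The symbol system}
Choose lifts $\tilde\theta\in\RR$ of the elements of $\Theta$, with $\tilde1=1$, and put
\[
\mathcal K=\{\un w\}\cup\{\un{\tilde\theta^p}\mid\theta\in\Theta\}\subseteq\RR^\times.
\]
We do not insert these constants directly into the encoding of $\Sigma_i$. Each $\kappa\in\mathcal K$ is replaced by an unknown $c_\kappa$, which is tied to $\kappa$ only by a global argument. This is what makes the system everywhere locally solvable.

Let $S\subseteq X^{(1)}$ be the finite set of zeros and poles of $w$, $w'$ and the elements of $\mathcal K$.

\begin{lem}\label{delta}
For each $\kappa\in\mathcal K$ there is $\delta_\kappa\in\kappa\,(1+\pi^{N+1}\RR)$ that is a $p$th power in $K_x$ for all $x\in S$.
\end{lem}

\begin{proof}
At a point $x\in S$ some element of $\RR$ has a pole, hence so does some element of $\RR_0$. Therefore an admissible polynomial in $t$ vanishes at $x$. Taking products, we find a non-constant admissible $h$ such that $h$ and $(\kappa-1)h$ vanish on $S$. Put
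\[
\delta_\kappa=1+\frac{(\kappa-1)h}{h+\pi^{N+1}}=\kappa-\frac{(\kappa-1)\pi^{N+1}}{h+\pi^{N+1}}.
\]
The first expression shows that $\delta_\kappa(x)=1$ for $x\in S$, so $\delta_\kappa\in K_x^{\times p}$. The second shows that $\delta_\kappa/\kappa\in1+\pi^{N+1}\RR$, since $h+\pi^{N+1}$ is admissible.
\end{proof}

\begin{construction}\label{encode}
To a system $\Sigma$ as in Lemma \ref{systems} we attach the following symbol system $\Sigma^*$.
\begin{enumerate}
\item[(a)] For each $\kappa\in\mathcal K$, take an unknown $c_\kappa$. Impose $D_m(c_\kappa)$ and $Q(c_\kappa,\pi b)$, where $b=w$ if $\kappa=\un w$ and $b=1$ otherwise.

\item[(b)] For each unknown $\xi$ of $\Sigma$, take unknowns $c_{\xi,0},c_{\xi,1},c_{\xi,2}$. Impose
\[
D_m(c_{\xi,j}),\quad Q(c_{\xi,j},\pi w^j)\quad(j=0,1,2),\qquad Q\big(c_{\xi,0}c_{\xi,1},\pi(1+w)\big).
\]

\item[(c)] For each equation $\xi+\eta=\omega$, impose $D_{m+2}(c_{\xi,0}c_{\eta,0}/c_{\omega,0})$. For each equation $\xi=\theta$, impose $D_{m+2}(c_{\xi,0}/c_{\un{\tilde\theta^p}})$.

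\item[(d)] For each equation $\xi\eta=\omega$, take a new unknown $B$ and impose
\[
Q(c_{\un1}c_{\eta,1},B),\qquad Q(c_{\un w}c_{\eta,2},wB),\qquad Q(c_{\xi,0}c_{\omega,1},B).
\]

\item[(e)] For $\kappa\in\mathcal K$, $z\in\{w,w'\}$ and $0\leq i,j<p$ with $(i,j)\neq(0,0)$, impose $(c_\kappa,z)=(\kappa^iz^j,y)$, with a new unknown $y$ each time.

\item[(f)] For $\kappa\in\mathcal K$ and $z\in\{w,w'\}$, impose $(c_\kappa/\kappa,z)=(\delta_\kappa,y)$, with a new unknown $y$ each time.
\end{enumerate}
The parameters of $\Sigma^*$ lie in a finite set independent of $\Sigma$, and $\Sigma^*$ is computable from $\Sigma$.
\end{construction}

\begin{prop}\label{lift}
If $\Sigma$ is solvable in $R$, then $\Sigma^*$ has a solution over $K$ with $c_\kappa=\kappa$ for all $\kappa$.
\end{prop}

\begin{proof}
Lift the value of each unknown $\xi$ to $\tilde\xi\in\RR$. Put $c_{\xi,j}=\un{w^j\tilde\xi^p}$ and $c_\kappa=\kappa$. Conditions (a) and (b) follow from Proposition \ref{D}, Lemma \ref{Q}(1) and \eqref{additive}.

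Since $\pi^2\mid p$, raising to the $p$th power defines a ring homomorphism $R\to\RR/\pi^2\RR$. So the elements $\tilde\xi^p$ satisfy the equations of $\Sigma$ modulo $\pi^2$, with each $\theta$ replaced by $\tilde\theta^p$. The arguments in (c) therefore lie in $1+\pi^{m+2}\RR$, and (c) holds.

For (d), put $b=1+w\tilde\eta^p$ and $B=\pi b$. We have $b\neq0$ because $\bar w\notin F^p$. Modulo $\pi^{m+2}\RR$, the first arguments of the three conditions are $\un b$, $\un{wb}$ and $\un{b\tilde\xi^p}$. So Lemma \ref{Q}(1) applies.

Condition (e) follows from $(\kappa^iz^j,z)=i(\kappa,z)$ when $i\neq0$, and from $(z^j,\kappa)=-j(\kappa,z)$ when $i=0$. In (f), take $y=1$.
\end{proof}

\begin{prop}\label{decode}
Suppose that {\rm(a)--(e)} have a solution over $K$ in which $(c_\kappa/\kappa,z)$ vanishes in $\Br K_x$ for all $\kappa\in\mathcal K$, $z\in\{w,w'\}$ and $x\in S$. Then $\Sigma$ is solvable in $F$. This applies in particular if $\Sigma^*$ is solvable over $K$.
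\end{prop}

\begin{proof}
The last assertion follows from (f) and Lemma \ref{delta}. By Lemma \ref{Q}(3), all the classes $c_\kappa$ and $c_{\xi,j}$ have level $\geq m$.

\smallskip\noindent\textbf{The constants.}
Let $x\notin S$. By (e), the residue of $(c_\kappa,z)$ at $x$ lies in the subgroup of $k(x)^\times/k(x)^{\times p}$ generated by $\kappa(x)^iz(x)^j$, for every $(i,j)\neq(0,0)$. If the classes of $\kappa(x)$ and $z(x)$ are dependent, one of these subgroups is trivial. If they are independent, two of these subgroups meet trivially. So the residue is zero.

The symbol $(\kappa,z)$ is also unramified at $x$. Together with the hypothesis at the points of $S$, this gives $(c_\kappa/\kappa,z)\in{}_p\Br X$. Hence $\lambda(c_\kappa/\kappa)\dlog\bar z\in\Lambda$ for $z=w,w'$. By \eqref{generic},
\begin{equation}\label{constants}
\lambda(c_\kappa)=\lambda(\kappa)\qquad(\kappa\in\mathcal K).
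\end{equation}

\smallskip\noindent\textbf{The unknowns and addition.}
Put $a_\xi=\lambda(c_{\xi,0})$. By (b) and Lemma \ref{Q}, we have $\lambda(c_{\xi,j})\in\bar w^jF^p$ and $a_\xi+\lambda(c_{\xi,1})\in(1+\bar w)F^p$. Since $1$ and $\bar w$ are independent over $F^p$, it follows that $\lambda(c_{\xi,1})=\bar wa_\xi$.

By Proposition \ref{D}, the map $\lambda$ vanishes on the arguments in (c). So $a_\xi+a_\eta=a_\omega$ for each equation $\xi+\eta=\omega$. Using \eqref{constants}, we also get $a_\xi=\theta^p$ for each equation $\xi=\theta$.

\smallskip\noindent\textbf{Multiplication.}
Consider an equation $\xi\eta=\omega$, and write $B=\pi^rb$ with $b\in\OO_E^\times$. Put
\[
f_1=1+\bar wa_\eta,\qquad f_2=\bar w+\lambda(c_{\eta,2}),\qquad f_3=a_\xi+\bar wa_\omega.
\]
Both $f_1$ and $f_2$ are non-zero, because $\bar w\notin F^p$. By (d), \eqref{constants} and Lemma \ref{Q}(2),
\[
f_1\dlog\bar b=r\,df_1,\qquad f_2\dlog(\bar w\bar b)=r\,df_2,\qquad f_3\dlog\bar b=r\,df_3.
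\]
If $p\mid r$, the first two equations give $\dlog\bar b=\dlog(\bar w\bar b)=0$, which is impossible. So $p\nmid r$, and the first and third equations give $d(f_3/f_1)=0$. Thus $a_\xi+\bar wa_\omega=e(1+\bar wa_\eta)$ for some $e\in F^p$. Comparing coefficients of $1$ and $\bar w$ yields $a_\omega=a_\xi a_\eta$.

The elements $a_\xi^{1/p}\in F$ therefore solve $\Sigma$.
\end{proof}

\begin{prop}\label{local}
For every $\Sigma$, conditions {\rm(a)--(e)} are solvable over $K$. The whole system $\Sigma^*$ is solvable over the henselization $M$ of $K$ at any non-trivial valuation.
\end{prop}

\begin{proof}
The conditions $D_s(1)$ and $Q(1,B)$ hold for every $B$. So setting all the $c_\kappa$ and $c_{\xi,j}$ equal to $1$, with $y=1$ in (e), solves (a)--(e) over $K$.

We now use Lemma \ref{alternative}. If $1+\pi^{N+1}\RR\subseteq M^{\times p}$, then $\delta_\kappa$ and $\kappa$ have the same class in $M$. The solution just given then also satisfies (f), with $y=z^{-1}$.

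If instead $\varepsilon\in M^{\times p}$, then $T(n)$ holds over $M$ for every $n$, with $y=y'=1$. Hence $D_s(c)$ holds for every $c$, with $n_{ij}=c$ and $y_{ij}=1+\pi^jw^i$. Then $Q(c,B)$ holds for all $c$ and $B$, with $n=c^{-1}$. So (a)--(d) impose no restriction. Taking $c_\kappa=\kappa$ solves (e) and (f), as in Proposition \ref{lift}.
\end{proof}

\subsection{Application to embedding problems and homogeneous spaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma_i$ be the systems of Lemma \ref{systems}. By Propositions \ref{lift} and \ref{decode}, the system $\Sigma_i^*$ is solvable over $K$ if and only if $\Sigma_i$ is solvable in $F$. By Proposition \ref{local}, it is always solvable over all the henselizations.

These statements concern the finite extension of the original field made in Section 2. Apply Lemma \ref{translate} to that extension and to the systems $\Sigma_i^*$. This gives embedding problems over the original field satisfying (2). They also satisfy (1), because the base change of a henselization to a finite extension is a product of henselizations.
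\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
The first assertion follows from Theorem \ref{main} and \eqref{orbits}. The set $\{i\mid Z_i(K)\neq\emptyset\}$ is recursively enumerable and not recursive, so its complement is not recursively enumerable. That complement therefore cannot be the union of a recursively enumerable set and a finite set.
\end{proof}

\begin{rmk}
Every finite split embedding problem over $K$ has a surjective solution, since $k$ is a large field \cite{Pop,HJ}. A solvable embedding problem is dominated by a split one. So Theorem \ref{main}(2) remains true if solutions over $K$ are required to be surjective.
\end{rmk}

\section{Weak approximation for classifying varieties}

Suppose that $G\to\Gamma$ has a solution over $K$. The associated space $Z$ is then isomorphic to $\SL_n/H$, where $H$ is a $K$-form of the kernel. The group $\SL_n$ satisfies weak approximation, and its orbits on $Z(K_x)$ are open and closed. By \eqref{orbits}, a family of local orbits at finitely many points lies in the closure of $Z(K)$ if and only if the corresponding local solutions come, up to conjugacy by the kernel, from one solution over $K$.

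A finite extension of $K_x$ has only finitely many $p$th power classes. So if the kernel has class at most $2$ and exponent dividing $p^2$, every solution over $K_x$ factors through a fixed finite quotient of $\Gal(\overline{K_x}/K_x)$, depending only on $L$ and $x$. Local solutions are therefore finite data, and they can be listed.

\begin{thm}\label{WA}
There are a finite Galois extension $L/K$ with group $\Gamma$, a finite set $S\subseteq X^{(1)}$, and a computable sequence of embedding problems $G_i\to\Gamma$ with the following properties. Each problem is solvable over $K$, and its kernel has class at most $2$ and exponent dividing $p^2$. No algorithm decides, given $i$ and a solution over $K_x$ for each $x\in S$, whether these local solutions come from a solution over $K$.
\end{thm}

\begin{proof}
We first work over the enlarged field of Section 2, with $S$ as in Section 3. Let $\Sigma_i^\circ$ consist of conditions (a)--(e) of $\Sigma_i^*$. It is solvable over $K$ by Proposition \ref{local}. By Propositions \ref{lift} and \ref{decode}, the system $\Sigma_i$ is solvable in $F$ if and only if $\Sigma_i^\circ$ has a solution over $K$ satisfying
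\begin{equation}\label{localcond}
c_\kappa=\kappa\quad\text{in }K_x^\times/K_x^{\times p}\qquad(\kappa\in\mathcal K,\ x\in S).
\end{equation}
This equivalence persists if $S$ is enlarged. So we may take $S$ to be the full inverse image of a finite set of closed points of the original curve.

Let $G_i\to\Gamma$ be the embedding problem over the original field attached to $\Sigma_i^\circ$ by Lemma \ref{translate}. By the construction in that lemma, $G_i$ maps computably onto the fixed group attached to the system with unknowns $c_\kappa$ and no equations. Condition \eqref{localcond} depends only on the composites of the local solutions with this map. We can therefore list the finitely many families of local solutions that satisfy it. An algorithm as in the statement, applied to each of them, would decide whether $\Sigma_i$ is solvable in $F$. This contradicts Lemma \ref{systems}.
\end{proof}

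The proof depends on wild ramification, and it gives no information on stabilizers of order prime to $p$. It also depends on Theorem \ref{lich}, whose direct analogue for curves over number fields can fail. We do not know whether the solvability of finite embedding problems over $\QQ(t)$ is decidable.

\end{document}
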